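\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dom}{\mathcal{P}^+}
\newcommand{\op}{\operatorname}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{clm}{Claim}
\numberwithin{equation}{section}

\title[Kostant's conjecture on $V(\rho)\otimes V(\rho)$]{Kostant's conjecture on $V(\rho)\otimes V(\rho)$ for semisimple and affine Kac--Moody Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a complex semisimple Lie algebra or an untwisted affine Kac--Moody Lie algebra. We prove that $V(\rho)\otimes V(\rho)$ contains $V(\lambda)$ for every dominant integral weight $\lambda\leq 2\rho$. This settles Kostant's conjecture, which was open in types $B$ and $C$, and the affine conjecture of Jeralds and Kumar. In the simply-laced types we prove more, including the conjecture of Biswal and Jeralds on $V(a\rho)\otimes V(b\rho)$. The main tools are a greedy construction of Lakshmibai--Seshadri paths and the presentation of Kostant--Kumar modules. No saturation theorem is used.
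\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a symmetrizable Kac--Moody Lie algebra over $\C$, and write $V(\lambda)$ for its irreducible representation with dominant integral highest weight $\lambda$. Every component $V(\lambda)$ of $V(\mu)\otimes V(\nu)$ satisfies $\lambda\leq\mu+\nu$ in dominance order. This condition is usually far from sufficient. The case $\mu=\nu=\rho$, the sum of the fundamental weights, is of special interest: for semisimple $\g$, the exterior algebra $\bigwedge\g$ is a direct sum of copies of $V(\rho)\otimes V(\rho)$ \cite{Kos}. Kostant predicted that here the condition is sufficient.

\begin{conjecture}[Kostant; see \cite{BZ}]\label{Kostant}
For $\g$ semisimple, every dominant integral $\lambda\leq2\rho$ satisfies $V(\lambda)\subset V(\rho)\otimes V(\rho)$.
\end{conjecture}

Berenstein and Zelevinsky \cite{BZ} settled type $A$. Chiriv\`i, Kumar and Maffei \cite{CKM} showed in all types that $V(d\lambda)\subset V(d\rho)\otimes V(d\rho)$ for any saturation factor $d$ of $\g$, and the exceptional types have been checked by machine (see \cite{CKM, BJ}). Type $D$ follows by combining \cite{CKM} with the recently announced saturation theorem for even spin groups \cite{OAI}. This route is closed in types $B$ and $C$, where $1$ is not a saturation factor. Particular families of components are constructed in \cite{Boy, BP}.

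Jeralds and Kumar \cite{JK} carried the problem over to untwisted affine Lie algebras. They obtained the statement up to a saturation factor in all types, and the exact statement for $A_n^{(1)}$. On this evidence, together with computations in low rank, they made the following conjecture.

\begin{conjecture}[{\cite[Conjecture 6.3]{JK}}]\label{affine}
Conjecture \ref{Kostant} holds for all untwisted affine Kac--Moody Lie algebras.
\end{conjecture}

We prove both conjectures.

\begin{theorem}\label{main}
Let $\g$ be a finite-dimensional semisimple Lie algebra or an untwisted affine Kac--Moody Lie algebra, and let $\lambda$ be a dominant integral weight. Then $V(\lambda)\subset V(\rho)\otimes V(\rho)$ if and only if $\lambda\leq2\rho$.
\end{theorem}

For the finite types $G_2$ and $F_4$ we quote the verification with LiE reported in \cite{CKM}. This also enters the proof for $G_2^{(1)}$ and $F_4^{(1)}$. Nothing else depends on a computer. The word ``untwisted'' cannot be dropped, since the statement fails for $A_2^{(2)}$ (Remark \ref{twisted}).

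In the simply-laced types, Theorem \ref{main} is a special case of the following result.

\begin{theorem}\label{ADE}
Let $\g$ be a simple or untwisted affine Lie algebra of type $A$, $D$ or $E$, and let $m\geq1$ be an integer. Let $\omega$ be zero or, in finite type, a minuscule dominant weight. Let $\lambda,\mu,\nu$ be dominant integral weights such that $\nu-m\rho$ and $m\rho+\omega-\mu$ are dominant. Suppose that $\lambda-\nu$ is a weight of $V(\mu)$. In the affine case, suppose also that $\mu$ has positive level and that this weight is $\delta$-maximal. Then $V(\lambda)\subset V(\mu)\otimes V(\nu)$.
\end{theorem}

Biswal and Jeralds \cite[Conjecture 2]{BJ} conjectured the next statement for all simple and untwisted affine $\g$. They proved it up to a saturation factor, and exactly for $A_n$ and $A_1^{(1)}$.

\begin{corollary}\label{BJconj}
Let $\g$ be as in Theorem \ref{ADE} and let $a\geq b\geq1$ be integers. For $\lambda$ dominant integral, $V(\lambda)\subset V(a\rho)\otimes V(b\rho)$ if and only if $\lambda-a\rho$ is a weight of $V(b\rho)$.
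\end{corollary}

We prove Theorem \ref{ADE} in Section \ref{paths}. We build a Lakshmibai--Seshadri path backwards from its endpoint $\lambda$, folding it whenever the weights of $V(\mu)$ allow. Folding paths to produce components goes back to Littelmann's proof of the Parthasarathy--Ranga Rao--Varadarajan (PRV) conjecture \cite{Lit}. What we add is a pair of inequalities, preserved by the construction, that force the path to start at $\mu$. In Section \ref{typeB} we deduce type $B_n$ from type $D_n$ by classical invariant theory. Type $C_n$ is treated in Section \ref{typeC}, by an induction based on the modules from Kumar's proof of the PRV conjecture \cite{Kum}. In Section \ref{affinesection} we pass to the remaining affine types. As in \cite{JK}, the Goddard--Kent--Olive construction lets us consider only $\delta$-maximal weights.

\section{Notation and conventions}

We follow \cite{Kac}. The simple roots of $\g$ are $\{\alpha_i\}_{i\in I}$, the Weyl group is $W$, and $\cP\supset\dom$ are the sets of integral and of dominant integral weights. For a real root $\alpha$ we fix a root vector $e_\alpha$, and for a weight $x$ we abbreviate
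$$x_\alpha:=\langle x,\alpha^\vee\rangle.$$
For $J\subset I$, let $Q_J^+$ be the set of nonnegative integral combinations of $\{\alpha_j\}_{j\in J}$. We write $V_J(\mu)$ for the irreducible representations of the corresponding Levi subalgebra. In the affine case $\delta=\sum a_i\alpha_i$ is the basic imaginary root.

Let $\cP(\mu)$ be the set of weights of $V(\mu)$, where $\mu$ has positive level if $\g$ is affine. This set is $W$-stable, and its dominant elements are the $\gamma\in\dom$ with $\gamma\leq\mu$. In the affine case it is stable under subtracting $\delta$, and $\gamma\in\cP(\mu)$ is called \textit{$\delta$-maximal} if $\gamma+\delta\notin\cP(\mu)$. Root strings in $\cP(\mu)$ are unbroken and symmetric. Hence, for $z\in\cP$, a real root $\eta$ and an integer $j\geq0$,
\begin{equation}\label{string}
z+j\eta\in\cP(\mu)\ \text{ and }\ z_\eta+j\geq0\quad\Longrightarrow\quad z\in\cP(\mu).
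\end{equation}
In finite type we also have $\cP(\mu)+\cP(\mu')\subset\cP(\mu+\mu')$. Finally, Weyl's formula gives
\begin{equation}\label{chrho}
\op{ch}V(\rho)=e^\rho\prod_{\alpha>0}(1+e^{-\alpha})^{\op{mult}\alpha}.
\end{equation}

We use two results from the literature on the conjectures.

\begin{proposition}[{\cite[Proposition 9]{CKM}, \cite[Proposition 5.1]{JK}}]\label{weight}
Let $\g$ be semisimple or untwisted affine. If $\lambda\in\dom$ and $\lambda\leq2\rho$, then $\lambda-\rho\in\cP(\rho)$.
\end{proposition}

\begin{proposition}[{\cite[Corollary 5.5]{JK} for $a=b$; \cite[Section 3]{BJ} in general}]\label{GKO}
Let $\g$ be untwisted affine and $a\geq b\geq1$. If $V(\lambda)$ is a component of $V(a\rho)\otimes V(b\rho)$, then so is $V(\lambda-k\delta)$ for every integer $k\geq0$.
\end{proposition}

\section{Lakshmibai--Seshadri paths and the simply-laced case}\label{paths}

In this section $\g,m,\omega,\lambda,\mu,\nu$ are as in Theorem \ref{ADE}, and $\Omega:=\cP(\mu)$. In finite type, every mention of $\delta$ is to be ignored. For real roots $\alpha,\zeta$, the integer $\langle\alpha,\zeta^\vee\rangle$ is symmetric in $\alpha$ and $\zeta$ and lies in $\{0,\pm1,\pm2\}$. It equals $\pm2$ only when $\alpha=\pm\zeta+r\delta$ for some $r\in\Z$.

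\subsection{The path model}
Note that $\nu$ is regular. A \textit{Lakshmibai--Seshadri (LS) path} of shape $\nu$ is a continuous piecewise linear path $\pi(t)$, $0\leq t\leq1$, with $\pi(0)=0$ and velocities in $W\nu$, subject to the following condition. If the velocity changes from $u\nu$ to $u'\nu$ at time $t$, then $u'$ is reached from $u$ by a sequence of steps $s_\zeta w\to w$, where $\ell(s_\zeta w)=\ell(w)+1$ and $t\,(w\nu)_\zeta\in\Z$.

\begin{theorem}[Littelmann \cite{Lit}]\label{LR}
Let $\pi$ be an LS path of shape $\nu$. If $\mu+\pi(t)$ is dominant for all $t$, then $V(\mu+\pi(1))\subset V(\mu)\otimes V(\nu)$.
\end{theorem}

\subsection{Admissible triples}
Consider a triple $(t,\gamma,w)$ with $0\leq t\leq1$, $w\in W$, and $\gamma\in\Omega$ a $\delta$-maximal weight. We put
$$\sigma:=t\,w\nu,\qquad x:=\gamma+\sigma.$$
One should think of $x$ as the position of the path at time $t$, and of $w\nu$ as its velocity. A positive real root $\alpha$ is an \textit{ascent} if $(w\nu)_\alpha>0$, and an \textit{inversion} otherwise. There are $\ell(w)$ inversions, and each has $(w\nu)_\alpha\leq-m$.

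\begin{definition}
The triple $(t,\gamma,w)$ is \emph{admissible} if $x$ is dominant and the following hold.
\begin{enumerate}
\item[(A)] If $\alpha$ is an ascent and $\gamma+n\alpha\in\Omega$ for an integer $n\geq1$, then $n\leq\sigma_\alpha$.
\item[(B)] If $\alpha$ is an inversion and $\gamma+\alpha\in\Omega$, then $x_\alpha\geq(1-t)m$.
\end{enumerate}
An ascent $\zeta$ is \emph{critical} if $k:=\sigma_\zeta$ is a positive integer and $\gamma+k\zeta\in\Omega$.
\end{definition}

Suppose that $x$ is dominant and $\zeta$ is critical. Then $\gamma_\zeta+k=x_\zeta\geq0$. So \eqref{string}, applied with $z=\gamma+\delta$, shows that $\gamma+k\zeta$ is again $\delta$-maximal.

\begin{lemma}\label{flow}
Let $(t,\gamma,w)$ be admissible, with $t>0$ and no critical ascent. Then there is $t'<t$ such that $(s,\gamma,w)$ is admissible for all $s\in[t',t]$, and either $t'=0$ or $(t',\gamma,w)$ has a critical ascent.
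\end{lemma}

\begin{proof}
There are finitely many pairs $(\alpha,n)$ with $\alpha$ an ascent, $n\geq1$ and $\gamma+n\alpha\in\Omega$. Let $t'$ be the largest value of $n/(w\nu)_\alpha$ among them, with $t'=0$ if there are none. Then $t'<t$, and (A) holds for $s\in[t',t]$. Condition (B) persists because $(w\nu)_\alpha\leq-m$ for inversions.

Suppose that $(\gamma+sw\nu)_{\alpha_i}<0$ for some $s\in[t',t]$. Then $\alpha_i$ is an ascent and $n:=-\gamma_{\alpha_i}>s(w\nu)_{\alpha_i}$. But $\gamma+n\alpha_i=s_i\gamma\in\Omega$, which contradicts $s\geq t'$.
\end{proof}

The next lemma is the heart of the proof.

\begin{lemma}\label{fold}
Let $(t,\gamma,w)$ be admissible with $0<t<1$. Let $\zeta$ be a critical ascent of least height, and put $k=\sigma_\zeta$. Then $\ell(s_\zeta w)=\ell(w)+1$, and the triple $(t,\gamma+k\zeta,s_\zeta w)$ is admissible, with the same point $x$.
\end{lemma}

\begin{proof}
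The point $x$ is unchanged since $s_\zeta\sigma=\sigma-k\zeta$. In the affine case, let $l>0$ be the level of $\sigma$. We establish four claims.

\begin{clm}\label{C1}
If $\alpha$ and $\alpha':=-s_\zeta\alpha$ are both ascents, then $\alpha=\zeta$.
\end{clm}

We have $\alpha+\alpha'=\langle\alpha,\zeta^\vee\rangle\zeta$. Suppose first that $\alpha+\alpha'=2\zeta$ and $\alpha\neq\zeta$. By symmetry we may take $\alpha=\zeta-r\delta$ with $r\geq1$. Then $\gamma+k\alpha\in\Omega$ and $\sigma_\alpha<k$, contradicting (A).

Suppose next that $\alpha+\alpha'=\zeta$, and put $n=\lceil\sigma_\alpha\rceil\leq k$. Since $\gamma_\alpha+n\geq x_\alpha\geq0$, we may subtract $(k-n)\alpha$ from $\gamma+k\zeta$ by \eqref{string}. Thus $\gamma+n\alpha+k\alpha'\in\Omega$. The integer
$$(\gamma+n\alpha)_{\alpha'}+k=x_{\alpha'}+\sigma_\alpha-n$$
exceeds $-1$, so \eqref{string} gives $\gamma+n\alpha\in\Omega$. By (A), $n=\sigma_\alpha$. So $\alpha$ is critical and of smaller height than $\zeta$, a contradiction.

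\begin{clm}
$\ell(s_\zeta w)=\ell(w)+1$.
\end{clm}

The difference $\ell(s_\zeta w)-\ell(w)$ is the number of ascents minus the number of inversions in the set $\{\alpha>0:s_\zeta\alpha<0\}$. Apart from the ascent $\zeta$, this set splits into pairs $\{\alpha,\alpha'\}$ with $\sigma_\alpha+\sigma_{\alpha'}>0$. By Claim \ref{C1}, each pair consists of one ascent and one inversion.

\medskip
For the last two claims, let $\alpha$ be a positive real root, and put $a=\langle\alpha,\zeta^\vee\rangle$ and $\xi=s_\zeta\alpha$. Then $(s_\zeta\sigma)_\alpha=\sigma_\xi$. Since $\gamma+k\zeta+n\alpha=\gamma+n\xi+(k+na)\zeta$ and $x_\zeta\geq0$, \eqref{string} gives
\begin{equation}\label{transfer}
\gamma+k\zeta+n\alpha\in\Omega\ \text{ and }\ k+na\geq0\quad\Longrightarrow\quad\gamma+n\xi\in\Omega.
\end{equation}

\begin{clm}
The new triple satisfies \textup{(A)}.
\end{clm}

If not, there is an $\alpha$ with $\sigma_\xi>0$ and $y:=\gamma+k\zeta+n\alpha\in\Omega$, where $n=\lfloor\sigma_\xi\rfloor+1$. If $\xi>0$ and $k+na\geq0$, then \eqref{transfer} contradicts (A) for the old triple. Four cases remain.

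\textit{Case $a=1$ and $\xi<0$.} Here $\eta:=-\xi=\zeta-\alpha$ is an inversion, and $\gamma-n\eta\in\Omega$ by \eqref{transfer}. If $x_\eta=0$, then $\gamma_\eta=\sigma_\xi=n-1$. Then $\gamma+\eta=s_\eta(\gamma-n\eta)\in\Omega$, which contradicts (B) because $t<1$. So $x_\eta>0$. Write $y=z+k\eta$ with $z=\gamma+(k+n)\alpha$. The integer $z_\eta+k=x_\eta+\sigma_\xi-n$ exceeds $-1$, so $z\in\Omega$. Since $0<\sigma_\alpha=\sigma_\xi+k<n+k$, this contradicts (A).

\textit{Case $a=-1$ and $n>k$.} Here $\sigma_\alpha=\sigma_\xi-k\geq0$, so $\alpha$ is an ascent. Write $y=z+k\xi$ with $z=\gamma+(n-k)\alpha$. Then $z_\xi+k=x_\xi+n-\sigma_\xi>0$, so $z\in\Omega$. Since $n-k>\sigma_\alpha$, this contradicts (A).

\textit{Case $a=2$.} Here $\alpha=\zeta+r\delta$, and $\sigma_\xi=rl-k>0$ forces $r\geq1$. Then $\gamma+(k+n)\zeta=y-nr\delta\in\Omega$, contradicting (A).

\textit{Case $a=-2$.} Here $\alpha=r\delta-\zeta$ with $r\geq1$, and $n>\sigma_\xi=k+rl$. Write $y=z+(n-k)\alpha$ with $z=\gamma+kr\delta$. Then $z_\alpha+n-k=x_\alpha+n-rl>0$, so $z\in\Omega$. This contradicts the $\delta$-maximality of $\gamma$.

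\begin{clm}
The new triple satisfies \textup{(B)}.
\end{clm}

Suppose that $\sigma_\xi<0$ and $\gamma+k\zeta+\alpha\in\Omega$. Then $\alpha\neq\zeta$ by (A), and $a\neq-2$ since otherwise $\sigma_\xi=k+rl>0$. So $\gamma+\xi\in\Omega$ by \eqref{transfer}. By \eqref{string}, we also have $\gamma+\alpha\in\Omega$ as long as the integer $x_\zeta+a$ is nonnegative.

If $\alpha$ is an inversion for $w$ and $x_\zeta+a\geq0$, apply the old condition (B) to $\alpha$. If $x_\zeta+a<0$, then $a=-1$ and $x_\zeta=0$. In that case $\xi=\alpha+\zeta$ is an inversion for $w$ with $x_\xi=x_\alpha$, and we apply (B) to $\xi$. Finally, suppose that $\alpha$ is an ascent for $w$. Then $a>0$, and $\xi>0$ by Claim \ref{C1}. So $\xi$ is an inversion for $w$, and $x_\alpha=x_\xi+ax_\zeta\geq x_\xi\geq(1-t)m$.
\end{proof}

\begin{lemma}\label{end}
If $(0,\gamma,w)$ is admissible, then $\gamma=\mu$.
\end{lemma}

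\begin{proof}
Here $\gamma=x$ is dominant. Put $\beta=\mu-\gamma$. In the affine case $\beta\not\geq\delta$, because $\gamma$ is $\delta$-maximal.

We first show that $\alpha_i\leq\beta$ implies $\gamma+\alpha_i\in\Omega$. Among the positive real roots $\alpha\leq\beta$ with $\gamma+\alpha\in W(\gamma+\alpha_i)$, choose one of greatest height. Suppose that $(\gamma+\alpha)_{\alpha_j}<0$ for some $j$. Then $(\beta-\alpha)_{\alpha_j}>0$, so $\alpha+\alpha_j\leq\beta$. In particular $\alpha+\alpha_j$ is not a multiple of $\delta$. Hence $\langle\alpha,\alpha_j^\vee\rangle=-1$ and $\gamma_{\alpha_j}=0$. Then $s_j(\gamma+\alpha)=\gamma+\alpha+\alpha_j$, against the choice of $\alpha$. So $\gamma+\alpha$ is dominant and at most $\mu$, and therefore $\gamma+\alpha_i\in\Omega$.

Thus, if $\alpha_i\leq\beta$, then $\alpha_i$ is an inversion by (A), and $\gamma_{\alpha_i}\geq m$ by (B). This gives $\beta_{\alpha_i}\leq\mu_{\alpha_i}-m\leq\omega_{\alpha_i}$. If $\alpha_i\not\leq\beta$, then $\beta_{\alpha_i}\leq0$. So $\omega-\beta$ is dominant. In finite type, $\omega$ is minimal among dominant weights, so $\beta=0$. In affine type, $-\beta$ is dominant of level zero. So $\beta\in\Z\delta$, and again $\beta=0$.
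\end{proof}

\subsection{Proof of Theorem \ref{ADE}}
By hypothesis, some $\delta$-maximal weight of $V(\mu)$ has the form $\gamma=\lambda-w\nu$. Choose one that is maximal in dominance order. The triple $(1,\gamma,w)$ has $x=\lambda$. It has no critical ascent $\zeta$, since $\gamma+k\zeta=\lambda-s_\zeta w\nu$ would be a larger choice. As all the $\sigma_\alpha$ are integers, (A) follows. Condition (B) is clear.

Starting from this triple, apply Lemma \ref{flow} whenever there is no critical ascent, and Lemma \ref{fold} whenever there is one. After the first step we have $t<1$. Each use of Lemma \ref{fold} raises $\gamma$ in dominance order, and always $\gamma\leq\mu$. So we reach $t=0$ after finitely many steps, and then $\gamma=\mu$ by Lemma \ref{end}.

The points $x$ trace out a continuous path $x(t)$ in the dominant chamber, with $x(0)=\mu$ and $x(1)=\lambda$. By Lemma \ref{fold}, $x(t)-\mu$ is an LS path of shape $\nu$. Theorem \ref{LR} completes the proof. \qed

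\begin{proof}[Proof of Corollary \ref{BJconj}]
The condition is necessary in any tensor product. For sufficiency, apply Theorem \ref{ADE} with $m=b$, $\mu=b\rho$, $\nu=a\rho$ and $\omega=0$. In the affine case, first add a multiple of $\delta$ to $\lambda$ so that $\lambda-a\rho$ becomes $\delta$-maximal, and then use Proposition \ref{GKO}.
\end{proof}

By Proposition \ref{weight}, the case $a=b=1$ proves Theorem \ref{main} in all simply-laced types, finite and affine.

\section{The case $\g=B_n$}\label{typeB}

Let $n\geq3$; the algebra $B_2=C_2$ is covered in the next section. Put $G=\op{Spin}(E)$ and $H=\op{Spin}(E_0)$, where $E_0$ is a nondegenerate hyperplane in $E=\C^{2n+1}$. These groups share a maximal torus. The spin representation $S$ of $G$ restricts to the sum $S^+\oplus S^-$ of the half-spin representations of $H$. Their highest weights $\omega^\pm=(\frac12,\dots,\frac12,\pm\frac12)$ are minuscule. We have $\rho=\rho_H+\omega^+$, where $\rho_H=(n-1,\dots,1,0)$.

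\begin{lemma}\label{FFT}
Every $H$-invariant linear form on $E_0^{\otimes N}\otimes S^+\otimes S^\pm$ is the restriction of a $G$-invariant linear form on $E^{\otimes N}\otimes S\otimes S$.
\end{lemma}

\begin{proof}
Since $S$ is self-dual, it suffices to treat an $H$-map $\psi:E_0^{\otimes N}\to\op{End}S$. We must find a $G$-map $E^{\otimes N}\to\op{End}S$ whose values on $E_0^{\otimes N}$ agree with those of $\psi$ as operators on $S^+$.

Clifford multiplication is a $G$-map $c:\bigwedge E\to\op{End}S$, and it identifies $\bigwedge E_0$ with $\op{End}S$. By the first fundamental theorem \cite{Wey}, the $O(E_0)$-maps $E_0^{\otimes N}\to\bigwedge E_0$ are spanned by the maps
$$v_1\otimes\dots\otimes v_N\longmapsto(v_{i_1},v_{j_1})\cdots(v_{i_r},v_{j_r})\;v_{l_1}\wedge\dots\wedge v_{l_s},$$
in which each index occurs once. The same formulas define $G$-maps on $E^{\otimes N}$.

An $SO(E_0)$-map is the sum of an $O(E_0)$-map and a map transforming by the determinant. Let $\Gamma$ be the volume element of the Clifford algebra of $E_0$. It is invertible, and it transforms by the determinant. So a map of the second kind is an $O(E_0)$-map followed by right multiplication by $\Gamma$. Since $\Gamma$ acts on $S^+$ by a scalar, the lemma follows.
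\end{proof}

\begin{theorem}\label{thmB}
Conjecture \ref{Kostant} holds in type $B_n$.
\end{theorem}

\begin{proof}
Let $\lambda\in\dom$ with $\lambda\leq2\rho$. Then $\lambda$ is a partition, and it is dominant for $H$. By \eqref{chrho}, $V(\rho)$ has the same character as $V_H(\rho_H)\otimes(S^+\oplus S^-)$. So Proposition \ref{weight} shows that $\lambda-\rho$ is a weight of $V_H(\mu)$, where $\mu=\rho_H+\omega^\pm$ for a suitable sign. Apply Theorem \ref{ADE} to $H$ with $m=1$, $\omega=\omega^\pm$ and $\nu=\rho$. We obtain a nonzero $H$-invariant form on
$$V_H(\lambda)^*\otimes V_H(\rho)\otimes V_H(\mu).$$

Let $u_1,\dots,u_n,u_{-n},\dots,u_{-1}$ be the standard weight basis of $E_0$. For a partition $\kappa$ with at most $n$ parts, let $t_\kappa\in E_0^{\otimes|\kappa|}$ be the tensor product of the vectors $u_1\wedge\dots\wedge u_j$, where $j$ runs over the column lengths of $\kappa$. Define $t_\kappa^-$ in the same way from $u_{-1},u_{-2},\dots$. Let $s^\pm\in S^\pm$ be highest weight vectors. Consider the three vectors
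$$t^-_\lambda,\qquad t_{\rho_H}\otimes s^+,\qquad t_{\rho_H}\otimes s^\pm.$$
Under $H$ they generate $V_H(\lambda)^*$, $V_H(\rho)$ and $V_H(\mu)$. Under $G$ they generate $V(\lambda)^*$, $V(\rho)$ and $V(\rho)$. For the last of these, note that $t_{\rho_H}$ does not involve $u_n$, so $t_{\rho_H}\otimes s^-$ is a Weyl group translate of $t_{\rho_H}\otimes s^+$ up to a scalar.

By complete reducibility, our form extends to an $H$-invariant form on $E_0^{\otimes N}\otimes S^+\otimes S^\pm$, where $N=|\lambda|+2|\rho_H|$. By Lemma \ref{FFT}, it then extends to a $G$-invariant form. The restriction of the latter to $V(\lambda)^*\otimes V(\rho)\otimes V(\rho)$ is nonzero.
\end{proof}

\section{The case $\g=C_n$}\label{typeC}

\subsection{Kostant--Kumar modules}
For now let $\g$ be any semisimple Lie algebra, and put $V=V(\rho)$ and $\Omega=\cP(\rho)$. For $p\in\cP$, let $\bar p$ be its dominant conjugate, and let $v_p\in V(\bar p)$ be an extremal vector of weight $p$. The following theorem combines a result of Kumar \cite{Kum} with the presentation of Demazure modules \cite{Jos, Pol}. It is also immediate from the presentation of $U(\g)(v_\lambda\otimes v_p)$ in \cite[Theorem 4.2]{GRV}.

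\begin{theorem}\label{KK}
Let $\lambda\in\dom$ and $p\in\cP$. As $\phi$ runs over $\op{Hom}_\g(V(\lambda)\otimes V(\bar p),V)$, the vectors $\phi(v_\lambda\otimes v_p)$ are exactly the $v\in V_{\lambda+p}$ such that $e_\alpha^{\max(0,-p_\alpha)+1}v=0$ for all positive roots $\alpha$.
\end{theorem}

We put this in a $W$-equivariant form. Let $\gamma\in\Omega$ and $p\in\cP$. For a root $\alpha$ with $\gamma_\alpha\geq0$, let $d_\alpha(\gamma,p)$ be the distance from $p_\alpha$ to the interval $[0,\gamma_\alpha]$. Set
$$V[\gamma,p]:=\{v\in V_\gamma:\ e_\alpha^{d_\alpha(\gamma,p)+1}v=0\text{ for all roots $\alpha$ with }\gamma_\alpha\geq0\}.$$
For $v\in V_\gamma$ and $j\geq\max(0,-\gamma_\alpha)$, the conditions $e_\alpha^{j+1}v=0$ and $e_{-\alpha}^{j+\gamma_\alpha+1}v=0$ are equivalent. So when $\gamma-p$ is dominant, $V[\gamma,p]$ is the space in Theorem \ref{KK}. Conjugating by $W$, we get in general
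\begin{equation}\label{coeff}
V[\gamma,p]=\bigl\{\phi(v_{\gamma-p}\otimes v_p):\ \phi\in\op{Hom}_\g\bigl(V(\overline{\gamma-p})\otimes V(\bar p),V\bigr)\bigr\}.
\end{equation}

\begin{lemma}\label{moves}
Let $\gamma\in\Omega$ and $p,p'\in\cP$.
\begin{enumerate}
\item Suppose that every root $\alpha$ with $\gamma_\alpha\geq0$ satisfies either $d_\alpha(\gamma,p')\leq d_\alpha(\gamma,p)$ or $\gamma+(d_\alpha(\gamma,p)+1)\alpha\notin\Omega$. Then $V[\gamma,p']\subset V[\gamma,p]$. The first alternative holds whenever $p'_\alpha$ lies between $0$ and $p_\alpha$.
\item Let $\zeta$ be a root with $p_\zeta=-1$, $\gamma_\zeta\geq0$ and $\gamma+\zeta\in\Omega$. Then $V[\gamma+\zeta,p+\zeta]=e_\zeta V[\gamma,p]$.
\item If $\rho-\gamma\in Q_J^+$, then $V[\gamma,p]$ equals the analogous space for the module $V_J(\rho)$ of the Levi subalgebra.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear from the definition. In (2), $e_\zeta$ kills $v_{\gamma-p}$ and sends $v_p$ to a nonzero multiple of $v_{p+\zeta}$, so we may apply \eqref{coeff}.

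In (3) we have $V_\gamma=V_J(\rho)_\gamma$. Let $\alpha$ be a root outside the Levi subalgebra, with $\gamma_\alpha\geq0$. If $\alpha>0$, then $\gamma+\alpha\notin\Omega$. If $\alpha<0$, then $\gamma-\alpha\notin\Omega$. This forces $\gamma_\alpha=0$, and again $\gamma+\alpha\notin\Omega$. So $\alpha$ imposes no condition.
\end{proof}

\subsection{The induction}

\begin{proposition}\label{propC}
Suppose that every simple factor of $\g$ has type $A$ or $C$. Then $V[\gamma,p]\neq0$ for all $\gamma\in\Omega$ and all regular $p\in\cP$.
\end{proposition}

\begin{proof}
We use induction on the rank and, for fixed rank, descending induction on the norm of $\gamma$. We may assume that $\g$ is simple and $\gamma$ is dominant. By Lemma \ref{moves}(1), we may replace $p$ by the conjugate of $\rho$ in its chamber. By Lemma \ref{moves}(3), we may assume that $\beta:=\rho-\gamma$ involves every simple root. Then $\beta_{\alpha_i}>0$ for some $i$, so \textit{$\gamma$ is not regular}.

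In the situation of Lemma \ref{moves}(2), the weight $p+\zeta=s_\zeta p$ is regular and $\gamma+\zeta$ is longer than $\gamma$, so induction applies. We may therefore assume that
\begin{equation}\label{stuck}
p_\zeta=-1\ \text{ and }\ \gamma+\zeta\in\Omega\quad\Longrightarrow\quad\gamma_\zeta<0.
\end{equation}
The roots with $p_\zeta=-1$ form a simple system. Since $\gamma$ is not regular, one of them has $\gamma_\zeta\geq0$, and hence $\gamma+\zeta\notin\Omega$. It follows that $\beta\not\geq\theta$, where $\theta$ is the highest root, because $\beta\geq\theta$ would give $\gamma+\zeta\in\cP(\gamma+\theta)\subset\Omega$. In type $A$ this contradicts our assumption on $\beta$. So $\g=C_n$ with $n\geq2$.

\medskip
\textit{The shape of $\gamma$.} Use the orthonormal basis $\epsilon_1,\dots,\epsilon_n$, in which $\rho=(n,\dots,1)$ and $\theta=2\epsilon_1$. Put $b_j=\beta_1+\dots+\beta_j$. All the $b_j$ are positive, $b_n$ is even, and some $b_j$ equals $1$. Let $k<n$ be the largest index with $b_k=1$. Then $\gamma_{k+1}\leq\rho_{k+1}-1$ and $\gamma_k\geq\rho_k-1$, and even $\gamma_k\geq\rho_k$ if $k\geq2$. Hence
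\begin{equation}\label{gap}
\gamma_k\geq n-k,\qquad\gamma_k-\gamma_{k+1}\geq1,\qquad\gamma_k-\gamma_{k+1}\geq2\ \text{ if }k\geq2.
\end{equation}

Call $\epsilon_1,\dots,\epsilon_k$ the \textit{single tokens}, and $\pm\epsilon_{k+1},\dots,\pm\epsilon_n$ the \textit{paired tokens}. The differences of distinct tokens are exactly the roots other than $\pm(\epsilon_i+\epsilon_j)$ with $i,j\leq k$.

If $\alpha$ is such a difference, then $\gamma+\alpha\in\Omega$. Indeed, adding $\alpha$ raises the sum of the $j$ largest absolute values of the coordinates by at most $2$, and $b_j\geq2$ for $j>k$. For $j\leq k$ it raises this sum by at most $1$, because $\gamma_k>\gamma_{k+1}$.

Among the remaining roots, those with $\gamma_\alpha\geq0$ are the $\epsilon_i+\epsilon_j$ with $i,j\leq k$. For these, $\gamma+\alpha\notin\Omega$, so they impose no condition on $V[\gamma,p]$.

\medskip
\textit{Configurations of tokens.} We say that a token $\tau$ has \textit{value} $(\gamma|\tau)$ and sits at the \textit{site} $(p|\tau)\in\Z$. Since $p\in W\rho$, the tokens sit at distinct sites in $[-n,n]$, and the site $0$ is vacant. A nonzero site $z\in[-n,n]$ is vacant exactly when a single token sits at $-z$. By \eqref{stuck}, of two tokens at consecutive sites, the right one has the larger value. Also, a paired token at the site $1$ has positive value.

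Call $p'\in\cP$ \textit{allowed} if $V[\gamma,p']\subset V[\gamma,p]$. We may delete vacant sites and close up the line, as long as the paired tokens stay symmetric about $0$. This keeps the order of the tokens and increases no distance between them. So it produces an allowed $p'$, by Lemma \ref{moves}(1). We aim for the following situation.
\begin{itemize}
\item[$(*)$] There is an allowed $p'$ for which the tokens sit at distinct sites, a single token $\epsilon_i$ sits at a site $z\neq0$, and a paired token $\tau$ sits at $z+1$.
\end{itemize}
Given $(*)$, the root $\zeta=\epsilon_i-\tau$ satisfies $p'_\zeta=-1$, $\gamma_\zeta>0$ and $\gamma+\zeta\in\Omega$. Moreover $\rho-\gamma-\zeta\in Q_J^+$, where $J=I\setminus\{k\}$ has type $A_{k-1}\times C_{n-k}$. Passing from $p'$ to $p'+\zeta$ exchanges the sites of $\epsilon_i$ and $\tau$, and moves $-\tau$ to $-z$. The single tokens are still at distinct sites, and the paired tokens are still at distinct nonzero sites. So $p'+\zeta$ is regular for $J$. Induction on the rank and Lemma \ref{moves}(2),(3) then give $V[\gamma,p]\neq0$.

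The paired tokens cut the line into a left ray, a right ray, a central interval $[-r,r]$, and mirror pairs of bounded intervals. We consider the following cases.

\medskip
\textit{Case 1: the left ray contains a single token.} Delete the vacant sites between the rightmost such token and the leftmost paired token. This gives $(*)$.

\textit{Case 2: some mirror pair of intervals contains a single token.} Say that the two intervals contain $h$ and $h'$ single tokens, with $h\geq h'$. Then they contain $h'$ and $h$ vacant sites, respectively. Delete $h'$ vacant sites from each. The first interval is now full and nonempty, so its last site gives $(*)$.

In the remaining cases, every single token lies in the central interval or in the right ray. So the paired tokens fill the sites $\pm(r+1),\dots,\pm(r+n-k)$, and the central interval contains $r$ single tokens. If $r=0$, the sites $1,\dots,n$ are all occupied, with positive and strictly increasing values. Then $\gamma$ is regular, which it is not. So $r\geq1$.

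\textit{Case 3: some central token has a positive site.} Let the last central token sit at $r-h$, where $0\leq h<r$. Delete the $h$ central sites to its right, and also the site $0$ if $h$ is odd. This gives $(*)$ with $z=r-\lceil h/2\rceil\geq1$.

\textit{Case 4: the central tokens fill the sites $-r,\dots,-1$.} Let $\epsilon_i$ be the token at $-r$, and let $\tau$ be the paired token at $-r-1$. Put $g=(\gamma|\epsilon_i-\tau)$, so that $g\geq\gamma_k-\gamma_{k+1}$.

For $0\leq c\leq\min(g-1,r+1)$, it is allowed to shift all the central tokens $c$ sites to the right. Indeed, the only distances that grow are those between a central token and a paired token on the left. Let $\alpha$ be the difference of two such tokens. All the sites between them are occupied, and the values increase from left to right. So $\gamma_\alpha\geq p_\alpha+g-1$, and $d_\alpha$ is zero after the shift.

We now reach $(*)$ in three subcases.
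\begin{itemize}
\item If $r\geq3$ is odd, delete the sites $0,\dots,r$. Then $z=(r-1)/2$.
\item If $r$ is even, then $k\geq2$, so $g\geq2$ by \eqref{gap}. Shift by $1$ and delete the sites $1,\dots,r$. Then $z=r/2$.
\item If $r=1$ and $g\geq3$, shift by $2$. Then $z=1$.
\end{itemize}

It remains to treat $r=1$ and $g\leq2$. Delete the sites $0$ and $1$. This gives an allowed $p'$ in which $\tau$, $\epsilon_i$ and $-\tau$ sit at $-1$, $0$ and $1$. Put $\zeta=\epsilon_i+\tau$, $\gamma'=\gamma+\zeta$ and $q=p'+\zeta$. By Lemma \ref{moves}(2),(3), it suffices to show that $V[\gamma',q]\neq0$, and we may work in the Levi subalgebra of type $J=I\setminus\{k\}$.

In $q$, the single tokens sit at distinct sites. The tokens $\pm\tau$ sit at $0$, and the other paired tokens sit at $\pm2,\dots,\pm(n-k)$. So $q':=q-\tau$ is regular for $J$, and $V[\gamma',q']\neq0$ by induction on the rank. We claim that $V[\gamma',q']\subset V[\gamma',q]$, which will finish the proof.

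Only the roots $\pm\alpha$ matter, where $\alpha=2\tau$ or $\alpha=\tau+\tau'$ for a paired token $\tau'\neq\pm\tau$. By \eqref{gap},
$$(\gamma'|\tau)=\gamma_i-g+1\geq\gamma_k-1\geq\max(\gamma_{k+1},\,n-k-1).$$
Hence $\gamma'_\alpha\geq0$. If $\gamma'_\alpha=0$, then $\alpha$ and $-\alpha$ impose the same condition, so it is enough to consider $\alpha$.

The last $n-k$ coordinates of a weight of $V_J(\rho)$ have absolute value at most $n-k$. So neither $\gamma'+2\tau$ nor $\gamma'+2(\tau+\tau')$ is a weight. Thus $\alpha$ imposes a condition on $V[\gamma',q]$ only if $\alpha=\tau+\tau'$ and $d_\alpha(\gamma',q)=0$. In that case $2\leq q_\alpha\leq\gamma'_\alpha$ and $q'_\alpha=q_\alpha-1$, so $d_\alpha(\gamma',q')=0$ as well. The claim follows from Lemma \ref{moves}(1).
\end{proof}

\begin{theorem}\label{finite}
Conjecture \ref{Kostant} holds for every semisimple Lie algebra.
\end{theorem}

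\begin{proof}
We may take $\g$ simple. In type $C_n$, let $\lambda\in\dom$ with $\lambda\leq2\rho$. By Proposition \ref{weight}, we may apply Proposition \ref{propC} with $\gamma=\lambda-\rho$ and $p=-\rho$. By \eqref{coeff}, there is a nonzero map $V(\lambda)\otimes V(\rho)\to V(\rho)$. Since $V(\rho)$ is self-dual, $V(\lambda)\subset V(\rho)\otimes V(\rho)$.

Types $A$, $D$ and $E$ were done in Section \ref{paths}, and type $B$ in Theorem \ref{thmB}. Types $G_2$ and $F_4$ are verified in \cite{CKM}.
\end{proof}

\section{Components of $V(\rho)\otimes V(\rho)$ in the remaining affine types}\label{affinesection}

Let $\g$ be untwisted affine, and let $\lambda=2\rho-\sum_{i\in I}c_i\alpha_i$ be dominant, with all $c_i$ nonnegative integers. By Proposition \ref{GKO}, we may assume that $\lambda+\delta\not\leq2\rho$. That is,
\begin{equation}\label{small}
c_i<a_i\quad\text{for some }i\in I.
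\end{equation}

\subsection{Reduction to a Levi subalgebra}

\begin{proposition}\label{Levi}
If $c_i\leq1$ for some $i$, then $V(\lambda)\subset V(\rho)\otimes V(\rho)$.
\end{proposition}

\begin{proof}
Put $J=I\setminus\{i\}$, which has finite type. By \eqref{chrho} and the Weyl--Kac formula, the multiplicity of $V(\lambda)$ in $V(\rho)\otimes V(\rho)$ is the coefficient of $e^{\lambda+\rho}$ in
$$e^{3\rho}\prod_{\alpha>0}\bigl((1-e^{-\alpha})(1+e^{-\alpha})^2\bigr)^{\op{mult}\alpha}.$$
Grade this product by the coefficient of $-\alpha_i$. If $c_i=0$, the multiplicity equals that of $V_J(\lambda)$ in $V_J(\rho)\otimes V_J(\rho)$, and Theorem \ref{finite} applies. If $c_i=1$, it equals the multiplicity of $V_J(\lambda)$ in
\begin{equation}\label{degreeone}
V_J(\rho)\otimes V_J(\rho)\otimes\mathfrak u,
\end{equation}
where $\mathfrak u$ is the sum of the root spaces $\g_{-\alpha}$ such that $\alpha_i$ has coefficient $1$ in $\alpha$. Note that $\mathfrak u\supset V_J(-\alpha_i)$.

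Let $\lambda'$ be the $J$-dominant weight in the $W_J$-orbit of $\lambda+\alpha_i$. The PRV theorem \cite{Kum, Mat} says that a tensor product contains the representation with extremal weight $\kappa+\kappa'$, for any extremal weights $\kappa,\kappa'$ of its two factors. So $V_J(\lambda')\subset V_J(\lambda)\otimes V_J(-\alpha_i)^*$. Equivalently, $V_J(\lambda)\subset V_J(\lambda')\otimes V_J(-\alpha_i)$. By Theorem \ref{finite}, it remains to show that $2\rho-\lambda'\in Q_J^+$.

We have $2\rho-(\lambda+\alpha_i)\in Q_J^+$. We reach $\lambda'$ from $\lambda+\alpha_i$ by repeatedly applying a reflection $s_j$, $j\in J$, to a weight $y$ with $r:=-y_{\alpha_j}>0$. At each step $r=-(\lambda+\alpha_i)_\eta$ for some positive root $\eta$ of $J$. Hence $r\leq|\langle\alpha_i,\eta^\vee\rangle|\leq3$, since $\g$ is untwisted. Suppose that $2\rho-y\in Q_J^+$. As $(2\rho-y)_{\alpha_j}=2+r$, the coefficient of $\alpha_j$ in $2\rho-y$ is at least $\lceil(2+r)/2\rceil\geq r$. So $2\rho-s_jy\in Q_J^+$ as well.
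\end{proof}

For $B_n^{(1)}$ and $C_n^{(1)}$ all the $a_i$ are at most $2$. So \eqref{small} and Proposition \ref{Levi} prove Theorem \ref{main} in these types.

\begin{remark}\label{twisted}
The computation leading to \eqref{degreeone} is also valid for $A_2^{(2)}$. Label the simple roots so that $\langle\alpha_1,\alpha_0^\vee\rangle=-4$. The weight $\lambda=2\rho-3\alpha_0-\alpha_1$ is dominant, with $\lambda_{\alpha_0}=0$. Its multiplicity in $V(\rho)\otimes V(\rho)$ is the dimension of the space of $sl_2$-invariants in $\C^2\otimes\C^2\otimes\op{Sym}^4\C^2$, which is zero.
\end{remark}

\subsection{The types $G_2^{(1)}$ and $F_4^{(1)}$}
Only a few weights remain, and we treat them with explicit words in the alphabet $I$. Two letters $i,j$ \textit{commute} if $\langle\alpha_j,\alpha_i^\vee\rangle=0$. Call a word \textit{thin} if, for any two consecutive occurrences of a letter $i$, the sum of $|\langle\alpha_j,\alpha_i^\vee\rangle|$ over the letters $j$ between them (with repetitions) is at least $2$. This is a variant of Stembridge's condition for full commutativity \cite{Ste}, and it is preserved by commutations. The \textit{weight} of a word is the sum of the corresponding simple roots. Let $F(u)$ be the set of letters that commutations can bring to the front of $u$, and let $L(u)$ be the set of letters that they can bring to the end.

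\begin{lemma}\label{words}
Let $u_1,\dots,u_s$ be thin words of total weight $\beta$. Suppose that the sets $F(u_j)$ are pairwise disjoint, and that the sets $L(u_j)$ are pairwise disjoint. Then $V(2\rho-\beta)\subset V(\rho)\otimes V(\rho)$.
\end{lemma}

\begin{proof}
Let $U=U(\mathfrak n^-)$, with Chevalley generators $f_i$. Then $V(\rho)=U/\sum Uf_i^2$. Taking $\mathfrak n^-$-coinvariants of $V(\rho)\otimes V(\rho)$, we see that the multiplicity in question is the dimension of the part of weight $-\beta$ in $U/\sum_i(f_i^2U+Uf_i^2)$.

For a thin word $u$, consider the linear form $\varphi_u$ on the free algebra in the $f_i$ that is $1$ on the commutation class of $u$ and $0$ on all other words. No word in this class contains a factor $ii$, or a factor $iji$ with $\langle\alpha_j,\alpha_i^\vee\rangle=-1$. So $\varphi_u$ kills the ideal of Serre relations, and it defines a nonzero form on $U$. It vanishes on $f_i^2U$ and on $Uf_i^2$. It also vanishes on $f_iU$ for $i\notin F(u)$, and on $Uf_i$ for $i\notin L(u)$.

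The graded dual of $U$ is a polynomial algebra, on which left and right multiplication by $f_i$ induce derivations. So $\varphi_{u_1}\cdots\varphi_{u_s}$ is nonzero, and it vanishes on $f_i^2U+Uf_i^2$ for every $i$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{main}]
By Proposition \ref{Levi}, we may assume that all $c_i\geq2$. We list the remaining weights and give words satisfying Lemma \ref{words} for each.

For $G_2^{(1)}$, write $\delta=\alpha_0+2\alpha_1+3\alpha_2$. Then \eqref{small} gives $c_2=2$. Dominance gives $2c_0\leq2+c_1$ and $2c_1\leq4+c_0$, so $c_0=2$ and $c_1\in\{2,3\}$. Take the words $012$ and $210$, together with the one-letter word $1$ if $c_1=3$.

For $F_4^{(1)}$, write $\delta=\alpha_0+2\alpha_1+3\alpha_2+4\alpha_3+2\alpha_4$, with $\alpha_3$ and $\alpha_4$ short. Then \eqref{small} gives $c_2=2$ or $c_3\leq3$. Dominance of $\lambda$ reads
\begin{gather*}
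2c_0\leq2+c_1,\qquad2c_1\leq2+c_0+c_2,\qquad2c_2\leq2+c_1+c_3,\\
2c_3\leq2+2c_2+c_4,\qquad2c_4\leq2+c_3.
\end{gather*}

Suppose first that $c_3\leq3$. Then $c_4=2$ and $c_1\leq5$, and the solutions are those in the table below. In each case take $01234$ and $43210$, together with the words in the last column. In the first seven rows, add the one-letter word $3$ if $c_3=3$.
$$
\begin{array}{c|c|l}
(c_0,c_1,c_2)&c_3&\text{further words}\\ \hline
(2,2,2)&2,3&\text{none}\\
(2,3,2)&2,3&1\\
(2,2,3)&2,3&2\\
(2,3,3)&2,3&1,\ 2\\
(2,4,4)&2,3&12,\ 21\\
(3,4,3)&2,3&1021\\
(3,4,4)&2,3&1021,\ 2\\
(2,3,4)&3&2132\\
(3,5,5)&3&102132,\ 21
\end{array}
$$
For each of these words, $F$ consists of the first letter alone and $L$ of the last letter alone. So Lemma \ref{words} applies.

Suppose now that $c_3\geq4$. Then $c_2=2$, and the inequalities give $c_0=2$, $c_3=4$ and $c_1,c_4\in\{2,3\}$. Take the word $0143234$, which has $F=\{0,4\}$ and $L=\{4\}$. Add $32310$ if $c_4=2$, or $324310$ if $c_4=3$. Both have $F=\{3\}$ and $L=\{0,3\}$. Finally, add the word $1$ if $c_1=3$. Again Lemma \ref{words} applies, and the proof is complete.
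\end{proof}

\end{document}
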